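\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title[$L^p$ well-posedness for constant-coefficient systems]{Well-posedness in $L^p$ for systems of evolution PDEs with constant coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which linear systems of evolution PDEs with constant coefficients are well posed, and which are stable for all times, in $L^p(\R^d)$ for $1<p<\infty$, $p\ne2$. The order, the size of the system and the dimension are arbitrary. The answer consists of Kreiss's condition for $p=2$ together with one algebraic condition on the characteristic polynomial, expressed through its self-similar limits. In particular, a system that is well posed for one $p\neq2$ is well posed for all $1<p<\infty$, with the same exponential growth rate.
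\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Dispersion preserves the $L^2$ norm of a wave, but it can destroy its other Lebesgue norms instantly. The free Schr\"odinger equation, for example, is ill posed in $L^p$ for every $p\ne2$. Dissipation has the opposite tendency, and the heat equation is well posed in all of these spaces. A general system mixes the two effects with transport, in proportions that depend on the direction and the size of the wavenumber.

We study initial value problems (IVPs) of the form
\begin{equation}\label{e:pde}
q_t+P(-i\nabla)q=0,\qquad q(x,0)=q_o(x),\qquad x\in\R^d,
\end{equation}
where $q$ takes values in $\mathbb C^N$ and $P(\xi)$ is an $N\times N$ matrix of complex polynomials. The question we address is: \emph{For which $P$ is the $L^p$ norm of the solution controlled by that of the initial condition?}

For $p=2$ the complete answer is the matrix theorem of Kreiss \cite{Kreiss}. For $p\ne2$ the question has been studied since the 1960s (see \cite{BTW,Thomee}), with answers for particular classes. H\"ormander \cite{Hormander} and Littman \cite{Littman} proved ill-posedness for the Schr\"odinger equation and the multi-dimensional wave equation. Brenner \cite{Brenner66} showed that a symmetric hyperbolic system is well posed exactly when its coefficient matrices commute, and later treated systems whose principal symbol has imaginary eigenvalues \cite{Brenner73}. At the other extreme, systems that are parabolic in the sense of Petrovskii are well posed in every $L^p$ \cite{Eidelman}. Conditions for maximum-norm estimates in several variables, for equations or their difference analogues, appear in \cite{Fedoryuk,RS}. To our knowledge no necessary and sufficient condition covering all $P$ has been given, even for scalar equations in the plane, and it was not known whether the answer can change as $p$ varies in $(1,2)$. We settle both points.

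Our starting point is an idea of Biondini and Trogdon \cite{BT}. They describe the Gibbs phenomenon for a scalar dispersive equation on the line by magnifying the solution at the rate dictated by the dispersion relation. The lower-order terms disappear in the limit, and a universal similarity solution remains. Here we magnify the characteristic polynomial of \eqref{e:pde} at all possible rates, in all affine coordinates of space-time frequency. Every magnification produces a self-similar model that inherits the estimates of the original problem. Our main finding is that \textit{these models detect every obstruction to $L^p$ estimates that is not already present in $L^2$}.

Several other ingredients come from earlier work. We rule out curved zero sets by Fefferman's use of Besicovitch sets and Y.~Meyer's lemma \cite{Fefferman}. Kenig and Tomas \cite{KT} applied that method to rational multipliers such as $(\xi_2-\xi_1^2+i)^{-1}$, and theirs is the closest precedent for our necessity proof. Localizing a polynomial at a zero is standard for hyperbolic equations \cite{ABG}. Estimating a polynomial by its monomials in one fixed coordinate system is the method of the Newton polyhedron \cite{GV}.

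Section~\ref{s:summary} states the results. In Section~\ref{s:necessity} we construct the similarity limits and prove that our condition is necessary. In Section~\ref{s:flat} we convert the condition into a resolvent estimate, and in Section~\ref{s:sufficiency} we prove that it is sufficient. Section~\ref{s:examples} contains examples and Section~\ref{s:remarks} some closing comments. Two appendices collect the facts about Fourier multipliers that we use.

We write $D=-i\nabla$, $S(t)=e^{-tP(D)}$, and $\|m\|_{M_p}$ for the norm of $m(D)$ on $L^p$. A matrix is in $M_p$ when its entries are. The frequency dual to $t$ is $\omega$, and we put $\zeta=(\omega,\xi)\in\R^n$ with $n=d+1$. The notation $a\asymp b$ means $C^{-1}b\le a\le Cb$.

\section{Summary of results}\label{s:summary}

\subsection{The criterion}

\begin{definition}
The IVP \eqref{e:pde} is \emph{stable} in $L^p$ if $\sup_{t\ge0}\|e^{-tP}\|_{M_p}<\infty$. It is \emph{well posed} in $L^p$ if the supremum over $0\le t\le1$ is finite.
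\end{definition}

By the semigroup property, $P$ is well posed exactly when $P+c$ is stable for some real $c$. By \cite{Kreiss}, stability in $L^2$ is equivalent to the existence of $K$ such that
\begin{equation}\label{e:kreiss}
\|(z+P(\xi))^{-1}\|\le K/\Re z,\qquad \Re z>0,\quad \xi\in\R^d .
\end{equation}

Call $w\in\Z^n$ a \emph{weight} if its entries are nonzero and pairwise distinct. They may have either sign. Let $y=(y_1,\dots,y_n)$ be real affine coordinates on $\R^n$, and let $G=\sum a_\alpha y^\alpha$ be a nonzero polynomial. Its \emph{initial form} $G_w$ is the sum of those nonzero terms for which $\alpha\cdot w$ is least. If $o$ is that least value and $A_s=\operatorname{diag}(s^{w_1},\dots,s^{w_n})$, then
\begin{equation}\label{e:initial}
G_w(y)=\lim_{s\downarrow0}s^{-o}G(A_sy).
\end{equation}

\begin{definition}
A nonzero polynomial $G$ on $\R^n$ is \emph{flat} if, in every affine coordinate system and for every weight $w$, the initial form $G_w$ has no zero in $(\R\setminus\{0\})^n$.
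\end{definition}

Thus flatness says that the dominant terms of $G$ never cancel along a curve $y_j=c_js^{w_j}$ with all $c_j\neq0$. Such a curve lies in no hyperplane. Nonzero affine functions are flat, because their initial forms are monomials.

\begin{theorem}[Stability in $L^p$]\label{t:main}
Let $1<p<\infty$ and $p\ne2$. The IVP \eqref{e:pde} is stable in $L^p$ if and only if it is stable in $L^2$ and the characteristic polynomial
\[
F(\omega,\xi)=\det\big(i\omega+P(\xi)\big)
\]
is flat on $\R^{d+1}$.
\end{theorem}

\subsection{Consequences}

The criterion does not involve $p$, which has the following implications.

\begin{corollary}[Independence of the exponent]\label{c:p}
Let $1\le p\le\infty$ and $p\ne2$.
\begin{itemize}
\item[(i)] If the IVP is stable in $L^p$, it is stable in $L^r$ for all $1<r<\infty$.
\item[(ii)] Suppose $\|e^{-tP(\xi)}\|\le Ce^{c_0t}$ for all $t\ge0$ and all $\xi$, and fix any $c>c_0$. If $1<p<\infty$, the IVP is well posed in $L^p$ if and only if $\det(c+i\omega+P(\xi))$ is flat. In that case $\|e^{-tP}\|_{M_r}\le C_re^{ct}$ for all $t\geq0$ and all $1<r<\infty$.
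\end{itemize}
\end{corollary}

\begin{proof}
Since $\|m\|_\infty\le\|m\|_{M_p}$, stability in $L^p$ implies stability in $L^2$. By interpolation it implies stability for an exponent in $(1,\infty)\setminus\{2\}$, and Theorem~\ref{t:main} gives (i). If the IVP is well posed in $L^p$, then $\|e^{-tP}\|_{M_p}\le Ce^{c_1t}$ for some $c_1$. Interpolation with the $L^2$ bound shows that $P+c$ is stable for some exponent different from $2$ but close to it. Now apply Theorem~\ref{t:main}, in both directions, to $P+c$.
\end{proof}

The hypothesis of (ii) holds for some $c_0$ exactly when the IVP is well posed in $L^2$, and this is necessary for well-posedness in any $L^p$. So (ii) is a complete criterion for well-posedness.

The next result says that, apart from finitely many transport velocities, dispersion must be dominated by dissipation.

\begin{corollary}[Dispersion versus dissipation]\label{c:sector}
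If the IVP is stable in $L^p$ for some $p\ne2$, there are real affine functions $\ell_1,\dots,\ell_J$ on $\R^d$ and a constant $C$ such that every eigenvalue $\lambda$ of $P(\xi)$ satisfies
\[
\min_j|\Im\lambda-\ell_j(\xi)|\le C\Re\lambda .
\]
\end{corollary}

This is proved in Section~\ref{s:flat}. Section~\ref{s:real} shows that the converse fails, even for scalar equations.

\section{Similarity limits: flatness is necessary}\label{s:necessity}

In this section the IVP is stable in $L^p$. As $M_p=M_{p'}$, we may assume $1<p<2$. We have noted that stability in $L^2$ follows, so the eigenvalues of $P(\xi)$ have nonnegative real parts.

For a polynomial $\Phi(z,\zeta)$ and $\tau>0$, write
\[
\Lambda_\tau\Phi(\zeta)=\frac{\tau\,\partial_z\Phi(\tau,\zeta)}{\Phi(\tau,\zeta)} .
\]
We first pass from the system to a scalar quantity.

\begin{lemma}\label{l:trace}
The polynomial $\Phi(z,\zeta)=\det(z+i\omega+P(\xi))$ has no zeros with $\Re z>0$ and $\zeta\in\R^n$, and $\sup_{\tau>0}\|\Lambda_\tau\Phi\|_{M_p(\R^n)}<\infty$.
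\end{lemma}

\begin{proof}
The first claim restates the location of the eigenvalues. The function $\Lambda_\tau\Phi$ is the trace of
\[
\tau\big(\tau+i\omega+P(\xi)\big)^{-1}=\int_0^\infty\tau e^{-\tau t}\,e^{-i\omega t}e^{-tP(\xi)}\,dt .
\]
The multiplier $e^{-i\omega t}e^{-tP(\xi)}$ acts on $L^p(\R^{d+1})$ as $S(t)$ in the space variables and a translation in the remaining one. Its norm is therefore bounded uniformly in $t$, and $\tau e^{-\tau t}dt$ is a probability measure.
\end{proof}

Suppose now that $F$ is not flat. Fix affine coordinates $y$, a weight $w$ and a point $c\in(\R\setminus\{0\})^n$ with $F_w(c)=0$. We regard $\Phi$ as a polynomial in $(z,y)$, which does not change any multiplier norm, and we put $W=\operatorname{diag}(w_1,\dots,w_n)$. Three successive magnifications will lead to a contradiction.

\subsection{The self-similar model}

\begin{lemma}\label{l:first}
There is a polynomial $\Psi(z,y)=\sum_kz^k\Psi_k(y)$ with the following properties.
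\begin{itemize}
\item[(a)] Each nonzero $\Psi_k$ satisfies $\Psi_k(A_sy)=s^{o_k}\Psi_k(y)$ for some $o_k$.
\item[(b)] The lowest nonzero coefficient $\Psi_k$ vanishes at $c$, and the highest does not.
\item[(c)] For each real $y$, the polynomial $\Psi(\cdot,y)$ is identically zero or has no zeros in $\Re z>0$.
\item[(d)] $\sup_{\tau>0}\|\Lambda_\tau\Psi\|_{M_p}<\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\Phi=\sum_{k=0}^Nz^kF_k(y)$, so that $F_0=F$ and $F_N=1$. For each nonzero $F_k$, let $o_k$ be its exponent in \eqref{e:initial}. Consider the lower boundary of the convex hull of the points $(k,o_k)$. Its first vertex has $k=0$ and its last has $k=N$. The initial form $(F_k)_w$ vanishes at $c$ for the first vertex but not for the last. Hence there are consecutive vertices $k'<k''$ with
\[
(F_{k'})_w(c)=0,\qquad (F_{k''})_w(c)\ne0 .
\]
Choose $a$ and $o$ such that $o_k+ak\ge o$ for all $k$, with equality exactly on the side joining these vertices. As $s\downarrow0$,
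\[
s^{-o}\Phi(s^az,A_sy)\longrightarrow\Psi(z,y):=\sum_{o_k+ak=o}z^k(F_k)_w(y).
\]
Properties (a) and (b) are immediate, and (c) follows from Hurwitz's theorem. By (b) and (c), $\Psi(\tau,c)\ne0$ for $\tau>0$, so $\Psi(\tau,y)\neq0$ for almost every $y$. At such points $(\Lambda_{s^a\tau}\Phi)(A_sy)\to\Lambda_\tau\Psi(y)$. Lemmas~\ref{l:trace} and~\ref{l:rules} give (d).
\end{proof}

\subsection{Magnification along the curve of zeros}

The next step uses the constant $\cR_p$ of a family of multipliers, which is defined in Appendix~\ref{a:mult}.

\begin{lemma}\label{l:second}
There are bounded functions $g_s(y)$, jointly continuous in $s>0$ and $y\in\R^n$, and a subspace $V\ne\R^n$ containing $Wc$, such that:
\begin{itemize}
\item[(a)] $\cR_p(\{g_s:s>0\})<\infty$;
\item[(b)] $g_s$ is constant along every direction in $A_sV$;
\item[(c)] $g_1$ is not constant along any direction outside $V$.
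\end{itemize}
\end{lemma}

\begin{proof}
Let $\gamma(s)=A_sc$, and let $\mu_k$ be the order of vanishing of $\Psi_k$ at $c$, with $\mu_k=\infty$ if $\Psi_k=0$. By Lemma~\ref{l:first}(a), this is also its order at every point $\gamma(s)$. For $\mu_k<\infty$, let $T_{k,s}$ be the homogeneous Taylor term of degree $\mu_k$ of $\Psi_k$ at $\gamma(s)$. Then
\begin{equation}\label{e:T}
T_{k,s}(A_sy)=s^{o_k}T_{k,1}(y).
\end{equation}
Let $\nu$ be the least $k$ with $\mu_k=0$, and put $b=\min_{k<\nu}\mu_k/(\nu-k)$. By Lemma~\ref{l:first}(b), $\nu$ exists and $0<b<\infty$. As $\varepsilon\downarrow0$,
\[
\varepsilon^{-b\nu}\Psi\big(\varepsilon^bz,\gamma(s)+\varepsilon y\big)\longrightarrow
H_s(z,y):=\sum_{\mu_k=b(\nu-k)}z^kT_{k,s}(y).
\]
The polynomial $H_s$ has degree $\nu$ in $z$, and its leading coefficient is a nonzero constant. At least one other coefficient is nonconstant. Moreover,
\begin{equation}\label{e:hom}
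H_s(\varepsilon^bz,\varepsilon y)=\varepsilon^{b\nu}H_s(z,y).
\end{equation}
By Hurwitz's theorem, $H_s(z,y)\ne0$ for $\Re z>0$ and all real $y$. Therefore $g_s=\Lambda_1H_s$ is jointly continuous, and $|g_s|\le\nu$.

For fixed $\varepsilon$, the functions $y\mapsto(\Lambda_{\varepsilon^b}\Psi)(\gamma(s)+\varepsilon y)$ are translates of a single multiplier, whose norm is bounded independently of $\varepsilon$. They converge pointwise to $g_s$. Lemma~\ref{l:rules} gives (a).

Let $V$ be the space of vectors $v$ with $\partial_vH_1=0$, the derivative being taken in $y$. It is a proper subspace, and \eqref{e:T} gives (b). If $1\le\mu_k<\infty$, all derivatives of $\Psi_k$ of order $\mu_k-1$ vanish on $\gamma$. Differentiating along $\gamma$ at $s=1$ gives $\partial_{\gamma'(1)}T_{k,1}=0$. Hence $Wc=\gamma'(1)\in V$.

Finally, suppose that $g_1$ is constant along a direction $v$. By \eqref{e:hom}, so is $\Lambda_\tau H_1$ for every $\tau>0$. For real $u$, the ratio $H_1(\tau,y+uv)/H_1(\tau,y)$ is then independent of $\tau$. It tends to $1$ as $\tau\to\infty$. Thus $v\in V$, which proves (c).
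\end{proof}

\subsection{The directions rotate}

\begin{proof}[Proof of Theorem~\ref{t:main}, necessity]
The $w_j$ are distinct and nonzero, and no $c_j$ vanishes. By Vandermonde's determinant, $Wc,W^2c,\dots,W^nc$ span $\R^n$. Since $Wc\in V\ne\R^n$, the space $V$ is not invariant under $W$. Choose $v\in V$ with $v':=Wv\notin V$. By Lemma~\ref{l:second}(c), there is a point $y^0$ for which
\[
g(u)=g_1(y^0+uv'),\qquad u\in\R,
\]
is not constant. Complete $v,v'$ to a basis with vectors $b_3,\dots,b_n$. For $\varepsilon>0$ consider the invertible affine map
\[
Y_\varepsilon(\eta)=y^0+\varepsilon^{-1}\eta_1v+\eta_2v'+\varepsilon\sum_{j\ge3}\eta_jb_j .
\]
Fix $\sigma\in\R$ and put $s=1+\varepsilon\sigma$. We have $A_sv=v+\varepsilon\sigma v'+O(\varepsilon^2)$. By Lemma~\ref{l:second}(b) and continuity,
\[
g_s\big(Y_\varepsilon(\eta)\big)=g_s\big(Y_\varepsilon(\eta)-\varepsilon^{-1}\eta_1A_sv\big)\longrightarrow g(\eta_2-\sigma\eta_1)
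\qquad(\varepsilon\downarrow0).
\]
The map $Y_\varepsilon$ is the same for all $\sigma$. So Lemmas~\ref{l:second}(a) and~\ref{l:rules} show that the family $\{g(\eta_2-\sigma\eta_1):\sigma\in\R\}$ on $\R^2$ has finite $\cR_p$. This contradicts Lemma~\ref{l:kakeya}, and $F$ must be flat.
\end{proof}

\section{Flat polynomials and the resolvent}\label{s:flat}

Flatness refers to infinitely many coordinate systems. We now show that finitely many of them control a flat polynomial everywhere. For $G=\sum a_\alpha y^\alpha$, define the majorant
\[
\langle G\rangle_y=\Big(\sum_\alpha|a_\alpha|^2y^{2\alpha}\Big)^{1/2}.
\]

\subsection{A finite cover}

\begin{lemma}\label{l:cover}
Let $\mathcal G$ be a finite set of flat polynomials on $\R^n$. There are finitely many affine coordinate systems $y^\kappa$ and a number $\delta>0$ such that each point of $\R^n$ satisfies, for some $\kappa$,
\begin{equation}\label{e:good}
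|G|\ge\delta\,\langle G\rangle_{y^\kappa}\qquad\text{for all }G\in\mathcal G .
\end{equation}
\end{lemma}

\begin{proof}
Let $E(y,\delta)$ be the closed set on which \eqref{e:good} holds for the system $y$. Choose a countable dense set $Z\subset\R^n$ having at most $n$ points on any hyperplane. If the lemma fails, no finite union of sets $E(y,\delta)$ contains all but finitely many points of $Z$. There is then a nonprincipal ultrafilter $\cU$ on $Z$ that contains $Z\setminus E(y,\delta)$ for all $y$ and $\delta$. All limits below are taken along $\cU$. A nonzero affine function vanishes at only finitely many points of $Z$, so we may divide by it.

We first construct coordinates adapted to $\cU$. Let $\mathcal A$ be a nonzero space of real affine functions. Some member $f$ of a basis of $\mathcal A$ has the largest modulus on a set in $\cU$. Then $f'\mapsto\lim f'/f$ is a nonzero linear functional on $\mathcal A$. Every element of its kernel is negligible compared with every element outside the kernel. Start from the space of all affine functions and pass repeatedly to the kernel. This gives a complete flag. Pick one function from each layer of the flag, choosing the constant $1$ in the layer that contains it. The other $n$ functions form a coordinate system $y$. The vector $X=(-\log|y_j|)_{j=1}^n$ satisfies
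\begin{equation}\label{e:X}
|X_j|\to\infty,\qquad |X_i-X_j|\to\infty\quad(i\ne j).
\end{equation}

We claim that $\lim|G|/\langle G\rangle_y>0$ for every flat $G$. This puts $Z\cap E(y,\delta)$ in $\cU$ for small $\delta$, which is the desired contradiction.

For each exponent $\alpha$ occurring in $G$, let $b_\alpha=\lim y^\alpha/\langle G\rangle_y$. These limits are finite, and the set $I=\{\alpha:b_\alpha\ne0\}$ is not empty. Let $L$ be the span of the differences of elements of $I$. Split $X=X'+X''$ with $X'\in L$ and $X''\perp L$. Since $(\alpha-\alpha')\cdot X$ has a finite limit for $\alpha,\alpha'\in I$, the vector $X'$ converges. If $\alpha\in I$ and $\beta\notin I$ occurs in $G$, then $(\beta-\alpha)\cdot X\to+\infty$.

Together with \eqref{e:X}, this shows that at some point of $Z$ the vector $X''$ has distinct nonzero entries and satisfies $(\beta-\alpha)\cdot X''>0$ for all such $\alpha,\beta$. These conditions are open and $L^\perp$ is a rational subspace. So they also hold for an integer vector $w\in L^\perp$. This $w$ is a weight, and $G_w=\sum_{\alpha\in I}a_\alpha y^\alpha$.

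Put $c_j=\lim(\operatorname{sgn}y_j)e^{-X_j'}\ne0$. For $\alpha,\alpha'\in I$ we have $b_\alpha/b_{\alpha'}=\lim y^{\alpha-\alpha'}=c^{\alpha-\alpha'}$. Fixing $\alpha'\in I$, we obtain
\[
\lim\frac{G}{\langle G\rangle_y}=\sum_{\alpha\in I}a_\alpha b_\alpha=b_{\alpha'}c^{-\alpha'}G_w(c),
\]
and this is nonzero by flatness.
\end{proof}

Given coordinates $y$, a point $\zeta$ at which no $y_j$ vanishes, and $0<\theta\le\frac12$, define the complex box
\[
Q_\theta(\zeta)=\{\zeta'\in\mathbb C^n:\ |y_j(\zeta')-y_j(\zeta)|\le\theta|y_j(\zeta)|\text{ for all }j\}.
\]
Divide each coordinate by its value at $\zeta$. Since all norms on polynomials of bounded degree are equivalent, every fixed polynomial $G$ satisfies
\begin{gather}
\sup_{Q_\theta(\zeta)}|G-G(\zeta)|\le C\theta\,\langle G\rangle_y(\zeta),\label{e:box1}\\
\sup_{Q_\theta(\zeta)}|G|\le C\sup_{Q_\theta(\zeta)\cap\R^n}|G|,\label{e:box2}
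\end{gather}
with $C$ depending only on $n$ and the degree.

\subsection{The resolvent estimate}

Write $B(\zeta)=i\omega+P(\xi)$.

\begin{lemma}\label{l:resolvent}
Suppose $F$ is flat. There are real affine functions $\ell_1,\dots,\ell_J$ of $\xi$ and a number $\theta>0$ such that, with
\[
L_j(\zeta)=\omega+\ell_j(\xi),\qquad\rho(\zeta)=\min_j|L_j(\zeta)|,
\]
every eigenvalue of $B(\zeta)$ has modulus at least $\theta\rho(\zeta)$. If the IVP is also stable in $L^2$, then
\begin{equation}\label{e:res}
\|B(\zeta)^{-1}\|\le C/\rho(\zeta)\qquad\text{whenever }\rho(\zeta)>0.
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:cover} to $F$. In each of the resulting systems at least one coordinate depends on $\omega$, and every such coordinate is a multiple of a function $\omega+\ell(\xi)$. Let $L_1,\dots,L_J$ list all these functions.

Let $\zeta$ lie on none of the coordinate hyperplanes, and use a system for which \eqref{e:good} holds at $\zeta$. By \eqref{e:box1}, $F$ has no zero in $Q_\theta(\zeta)$ if $\theta$ is a small enough constant. For complex $z$ with $|z|\le\theta\rho(\zeta)$, the point $(\omega-iz,\xi)$ belongs to $Q_\theta(\zeta)$. Therefore $\det(z+B(\zeta))=F(\omega-iz,\xi)\ne0$. This proves the eigenvalue bound on a dense set, and hence everywhere by continuity.

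The last step is a version of a known refinement of Kreiss's condition \cite{Miller}. Put $a=\theta\rho/2$. For $a/2\le z\le a$ we have $|\det(z+B)|\le(3/2)^N|\det B|$. Also $\|(z+B)^{-1}\|\le2K/a$, by \eqref{e:kreiss}. So the adjugate satisfies
\[
\|\adj(z+B)\|\le C|\det B|/a
\]
on this interval. It is a polynomial in $z$ of degree less than $N$, so the same bound holds at $z=0$ with a larger constant. This is \eqref{e:res}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:sector}]
By interpolation we may assume $1<p<\infty$, and then $F$ is flat by Section~\ref{s:necessity}. Apply the eigenvalue bound with $\omega=-\Im\lambda$. For this choice $\Re\lambda\ge0$ is an eigenvalue of $B(\zeta)$.
\end{proof}

\section{Comparison with transport: flatness is sufficient}\label{s:sufficiency}

Assume now that the IVP is stable in $L^2$ and that $F$ is flat. We factor the resolvent into an explicit part, built from the transport equations with symbols $i\ell_j$, and a remainder that is a multiplier in space-time.

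For $\Re z\ge0$ and $z\neq-i\ell_j(\xi)$, define
\[
h(z,\xi)=\Big(\sum_{j=1}^J\big(z+i\ell_j(\xi)\big)^{-1/2}\Big)^2,\qquad
m(z,\xi)=\frac{(z+P(\xi))^{-1}}{h(z,\xi)},
\]
using principal square roots. The summands have arguments in $[-\pi/4,\pi/4]$, so they cannot cancel:
\begin{equation}\label{e:h}
|h(z,\xi)|^{-1}\le2\min_j|z+i\ell_j(\xi)| .
\end{equation}
Write $m_\tau(\omega,\xi)=m(\tau+i\omega,\xi)$ for $\tau\ge0$.

\begin{lemma}\label{l:remainder}
For $1<r<\infty$ we have $\sup_{\tau\ge0}\|m_\tau\|_{M_r(\R^n)}<\infty$.
\end{lemma}

\begin{proof}
We begin with $\tau=0$. Apply Lemma~\ref{l:cover} again, now to $\mathcal G=\{F,L_1,\dots,L_J\}$, and let $y^\kappa$ and $\delta$ be the result. Fix a smooth function $\chi$ with $\chi=0$ on $(-\infty,\frac14]$ and $\chi=1$ on $[1,\infty)$. Off the coordinate hyperplanes of $y^\kappa$, put
\[
\varphi_\kappa=\prod_{G\in\mathcal G}\chi\bigg(\frac{|G|^2}{\delta^2\langle G\rangle_{y^\kappa}^2}\bigg).
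\]
Fix $\kappa$ and write $y=y^\kappa$. Applying $y^\beta\partial_y^\beta$ to $|G|^2$ or to $\langle G\rangle_y^2$ gives a function bounded by $C_\beta\langle G\rangle_y^2$. Hence $|y^\beta\partial_y^\beta\varphi_\kappa|\le C_\beta$ for all $\beta$. By Theorem~\ref{t:marc}, $\varphi_\kappa\in M_r$.

Let $\zeta$ be a point in the support of $\varphi_\kappa$ at which no $y_j$ vanishes. Then $|G(\zeta)|\ge\frac\delta2\langle G\rangle_y(\zeta)$ for $G\in\mathcal G$. By \eqref{e:box1}, for a small constant $\theta$,
\begin{equation}\label{e:tenth}
|G/G(\zeta)-1|\le\tfrac1{10}\quad\text{on }Q_\theta(\zeta),\qquad G\in\mathcal G .
\end{equation}
We estimate the three factors in $m_0=\adj B/(Fh)$ on this box.

First, $|F|\ge\frac9{10}|F(\zeta)|$. Second, each $(iL_j)^{-1/2}$ extends holomorphically to the box, with comparable modulus and with argument in $[-\pi/3,\pi/3]$. Thus $h(i\omega,\xi)$ extends holomorphically, and $|h|\ge C^{-1}/\rho(\zeta)$. Third, \eqref{e:res} and \eqref{e:tenth} give
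\[
\|\adj B\|\le C|F(\zeta)|/\rho(\zeta)
\]
at the real points of the box. By \eqref{e:box2}, this holds on the whole box.

It follows that $m_0$ extends holomorphically to $Q_\theta(\zeta)$, with a bound independent of $\zeta$. Cauchy's estimates give $\|y^\beta\partial_y^\beta m_0(\zeta)\|\le C_\beta$. So $\varphi_\kappa m_0\in M_r$, again by Theorem~\ref{t:marc}. At almost every point some $\varphi_\kappa$ equals $1$, and therefore
\[
m_0=\sum_\kappa(\varphi_\kappa m_0)\prod_{\kappa'<\kappa}(1-\varphi_{\kappa'})\in M_r .
\]

Now let $\tau>0$, and fix $\xi$. The rational function $(z+P(\xi))^{-1}$ has no poles in $\Re z>0$ and is $O(1/|z|)$ at infinity. By \eqref{e:res}, its poles on the imaginary axis are simple and lie among the points $-i\ell_j(\xi)$. By \eqref{e:h}, $m(\cdot,\xi)$ is a bounded holomorphic function in $\Re z>0$. It is thus the Poisson integral of its boundary values:
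\[
m_\tau(\omega,\xi)=\frac1\pi\int_\R\frac{\tau}{\tau^2+u^2}\,m_0(\omega-u,\xi)\,du .
\]
This is an average of translates of $m_0$, so $\|m_\tau\|_{M_r}\le\|m_0\|_{M_r}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}, sufficiency]
The function $(z+i\ell)^{-1/2}$ is the Laplace transform of $e^{-it\ell}/\sqrt{\pi t}$. Hence $h(z,\xi)=\int_0^\infty e^{-zt}k_t(\xi)\,dt$, where
\[
k_t(\xi)=\sum_{j,j'=1}^J\frac1\pi\int_0^t\frac{e^{-is\ell_j(\xi)-i(t-s)\ell_{j'}(\xi)}}{\sqrt{s(t-s)}}\,ds .
\]
Each of the $J^2$ terms is an average of symbols of translations multiplied by unimodular constants. So $\|k_t\|_{M_r}\le J^2$.

Let $f$ be a Schwartz function with values in $\mathbb C^N$. For $\tau>0$ set
\[
u=\mathbf 1_{t>0}\,e^{-\tau t}S(t)f,\qquad v=\mathbf 1_{t>0}\,e^{-\tau t}k_t(D)f .
\]
Both functions belong to $L^2(\R^{d+1})$, and their space-time Fourier transforms satisfy $\hat u=m_\tau\hat v$. By Lemma~\ref{l:remainder},
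\[
\|u\|_{L^r(\R^{d+1})}\le C_r\|v\|_{L^r(\R^{d+1})}\le C_r'\,\tau^{-1/r}\|f\|_r .
\]
Taking $\tau=1/T$, we find that for all $T>0$ and $1<r<\infty$,
\begin{equation}\label{e:mean}
\Big(\int_0^T\|S(t)f\|_r^r\,dt\Big)^{1/r}\le C_r''\,T^{1/r}\|f\|_r .
\end{equation}
This estimate can be read entry by entry. It is unchanged when a scalar symbol is replaced by its complex conjugate, as one sees from the isometry $f(x)\mapsto\overline{f(-x)}$. So it also holds for the adjoints $S(t)^*$.

We finish with a standard averaging argument for semigroups (cf.\ \cite{vanCasteren}). For Schwartz functions $f$ and $g$, H\"older's inequality and \eqref{e:mean} with $r=p$ and $r=p'$ give
\[
T\,|(S(T)f,g)|=\Big|\int_0^T\big(S(t)f,S(T-t)^*g\big)\,dt\Big|\le CT\|f\|_p\|g\|_{p'} .
\]
Thus $S(T)$ is bounded on $L^p$, uniformly in $T$.
\end{proof}

\section{Examples}\label{s:examples}

Two rules are convenient for checking flatness.
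\begin{itemize}
\item[(i)] A product is flat if and only if each factor is, because initial forms are multiplicative.
\item[(ii)] A nonzero polynomial $G$ is flat if $|G|$ is comparable on $\R^n$ to a finite sum of products of absolute values of real affine functions.
\end{itemize}
To see (ii), note that $G$ is flat exactly when, for every $y$ and $w$, the order in $s$ of $G(A_sc)$ is the same for all $c\in(\R\setminus\{0\})^n$. Nonzero affine functions have this property, and it is inherited by sums of products of their absolute values.

\subsection{Example: conservative systems}

If all eigenvalues of $P(\xi)$ are imaginary, Corollary~\ref{c:sector} shows that stability for some $p\ne2$ forces each of them to be one of finitely many affine functions $i\ell_j(\xi)$. This is the obstruction found in \cite{Brenner66,Hormander,Littman}.

For the equations of \cite{BT}, we have $P(\xi)=i\Omega(\xi)$ with $\Omega$ a real polynomial of degree $k\ge2$ and leading coefficient $\Omega_k$. Give $(\omega,\xi)$ the weight $(-k,-1)$. For any $c$, the initial form of $c+i\omega+P$ is $i(\omega+\Omega_k\xi^k)$, which vanishes at $(-\Omega_k,1)$. This is the limit that produces their similarity solution.

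\subsection{Example: real symbols}\label{s:real}

Let $d=2$ and
\[
P(\xi)=(\xi_2-\xi_1^2)^4+\xi_1^6 .
\]
This symbol is real and nonnegative, so the conclusion of Corollary~\ref{c:sector} holds trivially. It also exceeds a multiple of $|\xi|^3$ at infinity, so $L^2$ solutions are smooth for $t>0$. Nevertheless, the IVP is ill posed in $L^p$ for every $p\ne2$. Indeed, with the weight $(-3,-1,-2)$ for $(\omega,\xi_1,\xi_2)$, the initial form of $c+i\omega+P$ is $(\xi_2-\xi_1^2)^4$, which vanishes at $(1,1,1)$.

If $\xi_1^6$ is replaced by $\xi_1^8$, then $|F|\asymp|\omega|+\xi_1^8+\xi_2^4$ and the IVP is stable for $1<p<\infty$. The same conclusion holds for the degenerate symbol $\xi_1^2\xi_2^2(\xi_1-\xi_2-1)^2$, by rule (ii).

\subsection{Example: linearized compressible flow}

The system
\[
\varrho_t+\nabla\cdot u=0,\qquad u_t+\nabla\varrho=\Delta u
\]
is stable in $L^2$ by the energy identity, and
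\[
\det(z+P(\xi))=(z+|\xi|^2)^{d-1}\big(z^2+(z+1)|\xi|^2\big).
\]
For $z=1+i\omega$ the last factor equals $(2+i\omega)\big(|\xi|^2+i\omega+(2+i\omega)^{-1}\big)$. Its modulus is comparable to $(1+|\omega|)(1+|\omega|+|\xi|^2)$. By Corollary~\ref{c:p}, the IVP is well posed for $1<p<\infty$, with subexponential growth.

For $z=i\omega$ and $d\ge2$, use the coordinates $y_1=\omega+\xi_1$, $y_2=\xi_2$, $y_3=\omega-\xi_1$, followed by the remaining $\xi_j$, with the weight $(4,5,6,\dots)$. The initial form of the last factor is $y_2^2-y_1y_3$. So the IVP is not stable for any $p\ne2$. This agrees with the behavior of the diffusion waves studied in \cite{HZ}.

\subsection{Example: the endpoint $p=1$}\label{s:endpoint}

For $d\ge2$, the matrices $\operatorname{diag}(|\xi|^2,0,\dots,0)$ and $\xi\xi^{\mathsf T}$ have the same characteristic polynomial, and both are stable in $L^2$. The first is stable in $L^1$. For the second, $e^{-tP}$ converges as $t\to\infty$ to $I-\xi\xi^{\mathsf T}/|\xi|^2$. Stability in $L^1$ would force this limit to agree almost everywhere with the Fourier transform of a finite measure, which is impossible because it has no continuous extension to the origin. So no condition on $F$ can extend Theorem~\ref{t:main} to $p=1$.

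\section{Concluding remarks}\label{s:remarks}

We have characterized the constant-coefficient systems that are stable or well posed in $L^p$ for $1<p<\infty$. We add a few comments.

{\bf 1.} The criterion is finite in nature. For polynomials of bounded degree, $G_w$ depends only on the ordering of finitely many numbers $\alpha\cdot w$, so a finite list of weights suffices. Flatness and \eqref{e:kreiss} are then first-order statements about the real and imaginary parts of the coefficients of $P$. By the Tarski--Seidenberg theorem, the $L^p$-stable symbols of a given size and degree form a semialgebraic set.

{\bf 2.} Independence of $p$ is not a general property of multipliers with curved singular sets. The Bochner--Riesz means, for example, can be bounded for some exponents $p\ne2$ and unbounded for others. Evolution problems are more rigid because time is at our disposal. In Lemmas~\ref{l:first} and~\ref{l:second}, the time scale $1/\tau$ is chosen so that the curved set is seen at full amplitude.

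{\bf 3.} The frequency $\omega$ is treated on the same footing as $\xi$. Galilean transformations are then changes of affine coordinates, so different eigenvalues and different parts of frequency space may have different transport velocities. The proof never separates the eigenvalues or diagonalizes $P$.

{\bf 4.} We have not treated difference schemes, nor the rate at which estimates fail when $F$ is not flat. For $p=1$ and $p=\infty$ our conditions are necessary, but Section~\ref{s:endpoint} shows that they are not sufficient.

\appendix

\section{Brief review of Fourier multipliers}\label{a:mult}

The space $M_p(\R^n)$ is an algebra, and $\|m\|_\infty\le\|m\|_{M_p}=\|m\|_{M_{p'}}$. Its norm is invariant under invertible affine changes of variable. We use the Marcinkiewicz theorem in the following form; see \cite[Section~6.2]{Grafakos}.

\begin{theorem}\label{t:marc}
Let $m$ be smooth off the coordinate hyperplanes, with $|y^\beta\partial^\beta m(y)|\le C_\beta$ there for all $\beta$. Then $m\in M_r(\R^n)$ for $1<r<\infty$.
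\end{theorem}

For a family $\mathcal F$ of bounded functions and $1<p<\infty$, let $\cR_p(\mathcal F)$ be the least constant $C$ such that
\[
\Big\|\Big(\sum_j|m_j(D)f_j|^2\Big)^{1/2}\Big\|_p\le C\,\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_p
\]
for all finite choices of $m_j\in\mathcal F$ and $f_j\in L^2\cap L^p$. Part (a) below is Meyer's observation; see \cite{Fefferman}.

\begin{lemma}\label{l:rules}
\hfill
\begin{itemize}
\item[(a)] The family of all translates of $m$ has $\cR_p\le C_p\|m\|_{M_p}$.
\item[(b)] Composing all members of a family with one invertible affine map does not change $\cR_p$.
\item[(c)] If $m_{\sigma,\varepsilon}\to m_\sigma$ almost everywhere for each $\sigma$, and $\cR_p(\{m_{\sigma,\varepsilon}\}_\sigma)\le C$ for each $\varepsilon$, then $\cR_p(\{m_\sigma\}_\sigma)\le C$. The same holds for the norm of a single multiplier.
\item[(d)] If all members depend only on $(\eta_1,\eta_2)$, their constant on $\R^2$ is at most their constant on $\R^n$.
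\end{itemize}
\end{lemma}

\begin{proof}
For (a), write $m(D+\zeta)=e^{-i\zeta\cdot x}m(D)e^{i\zeta\cdot x}$. The modulations do not affect either side of the inequality, and a bounded operator on $L^p$ extends to $L^p(\ell^2)$ by the Marcinkiewicz--Zygmund theorem \cite[Section~5.5]{Grafakos}. Part (b) follows from a linear change of $x$ and a common modulation. In (c) the symbols are bounded by $C$, so $m_{\sigma,\varepsilon}(D)f\to m_\sigma(D)f$ in $L^2$. Pass to a subsequence converging almost everywhere and use Fatou's lemma. For (d), multiply each $f_j$ by one fixed function of the remaining variables.
\end{proof}

Since $\cR_p$ is defined through finite subfamilies, part (c) only needs to be applied to finitely many $\sigma$ at a time.

\section{Multipliers with a rotating direction}\label{a:kakeya}

We use the Besicovitch construction in the following form \cite{Fefferman}, \cite[Chapter~X, Section~1]{Stein}. For each $\varepsilon>0$ there are finitely many rectangles $R_j\subset\R^2$ of length $1$, with unit vectors $u_j$ parallel to their long sides, such that the translates $R_j+2u_j$ are pairwise disjoint and
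\[
\Big|\bigcup_jR_j\Big|\le\varepsilon\sum_j|R_j| .
\]
The next lemma is Fefferman's argument, with the Hilbert transform replaced by an arbitrary profile.

\begin{lemma}\label{l:kakeya}
Let $g$ be a bounded, continuous, nonconstant function on $\R$, and let $1<p<2$. Then $\cR_p(\{g(\eta_2-\sigma\eta_1):\sigma\in\R\})=\infty$.
\end{lemma}

\begin{proof}
The kernel of $g(D)$ is not supported at the origin, since otherwise $g$ would be a bounded polynomial. After replacing $\eta$ by a nonzero multiple of itself, we may assume that $2$ belongs to the support of the kernel. Choose $\psi\in C_c^\infty(-\frac12,\frac12)$ with $|\psi|\le1$ and $(g(D)\psi)(2)\ne0$. By continuity there is $a\in(0,\frac12)$ such that
\begin{equation}\label{e:profile}
|(g(\lambda D)\psi)(x)|\ge a\qquad\text{for }|x-2|\le a,\quad1\le\lambda\le1+a .
\end{equation}

Write $\eta_2-\sigma\eta_1=\lambda_\sigma\,e_\sigma\cdot\eta$, where $\lambda_\sigma=\sqrt{1+\sigma^2}$ and $e_\sigma$ is a unit vector. The $e_\sigma$ with $\lambda_\sigma\le1+a$ fill an arc. Take the rectangles above, and cover the unit circle by a fixed number of rotated copies of this arc. For one copy, the rectangles whose $u_j$ lies in it carry a fixed fraction of $\sum|R_j|$. Keep only those and rotate the configuration. We then have $u_j=e_{\sigma_j}$ with $\lambda_{\sigma_j}\le1+a$, and $|\bigcup R_j|\le C\varepsilon\sum|R_j|$, where $C$ depends only on $a$.

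Let $x_j$ be the center of $R_j$, and put $f_j(x)=\psi(u_j\cdot(x-x_j))\mathbf 1_{R_j}(x)$. The operator $T_j$ with symbol $g(\eta_2-\sigma_j\eta_1)$ acts as $g(\lambda_{\sigma_j}D)$ on each line parallel to $u_j$. By \eqref{e:profile}, $|T_jf_j|\ge a$ on a subset of $R_j+2u_j$ of area $2a|R_j|$. These subsets are disjoint, so
\[
\Big\|\Big(\sum_j|T_jf_j|^2\Big)^{1/2}\Big\|_p\ge a\Big(2a\sum_j|R_j|\Big)^{1/p}.
\]
On the other hand, H\"older's inequality gives
\begin{align*}
\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_p
&\le\Big|\bigcup_jR_j\Big|^{\frac1p-\frac12}\Big(\sum_j|R_j|\Big)^{1/2}\\
&\le(C\varepsilon)^{\frac1p-\frac12}\Big(\sum_j|R_j|\Big)^{1/p}.
\end{align*}
Letting $\varepsilon\downarrow0$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABG} M.~F. Atiyah, R.~Bott and L.~G{\aa}rding, ``Lacunas for hyperbolic differential operators with constant coefficients I'', \textit{Acta Math.} \textbf{124} (1970), 109--189.

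\bibitem{BT} G.~Biondini and T.~Trogdon, ``Gibbs phenomenon for dispersive PDEs on the line'', arXiv:1411.6142.

\bibitem{Brenner66} P.~Brenner, ``The Cauchy problem for symmetric hyperbolic systems in $L_p$'', \textit{Math. Scand.} \textbf{19} (1966), 27--37.

\bibitem{Brenner73} P.~Brenner, ``The Cauchy problem for systems in $L_p$ and $L_{p,\alpha}$'', \textit{Ark. Mat.} \textbf{11} (1973), 75--101.

\bibitem{BTW} P.~Brenner, V.~Thom\'ee and L.~B. Wahlbin, \textsl{Besov Spaces and Applications to Difference Methods for Initial Value Problems}, Lecture Notes in Math. 434, Springer, 1975.

\bibitem{Eidelman} S.~D. Eidelman, \textsl{Parabolic Systems}, North-Holland, 1969.

\bibitem{Fedoryuk} M.~V. Fedoryuk, ``On the stability in $C$ of the Cauchy problem for finite-difference and partial differential equations'', \textit{USSR Comput. Math. Math. Phys.} \textbf{7} (1967).

\bibitem{Fefferman} C.~Fefferman, ``The multiplier problem for the ball'', \textit{Ann. of Math.} \textbf{94} (1971), 330--336.

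\bibitem{GV} S.~Gindikin and L.~R. Volevich, \textsl{The Method of Newton's Polyhedron in the Theory of Partial Differential Equations}, Kluwer, 1992.

\bibitem{Grafakos} L.~Grafakos, \textsl{Classical Fourier Analysis}, 3rd ed., Springer, 2014.

\bibitem{HZ} D.~Hoff and K.~Zumbrun, ``Multi-dimensional diffusion waves for the Navier--Stokes equations of compressible flow'', \textit{Indiana Univ. Math. J.} \textbf{44} (1995), 603--676.

\bibitem{Hormander} L.~H\"ormander, ``Estimates for translation invariant operators in $L^p$ spaces'', \textit{Acta Math.} \textbf{104} (1960), 93--140.

\bibitem{KT} C.~E. Kenig and P.~A. Tomas, ``$L^p$ behavior of certain second order partial differential operators'', \textit{Trans. Amer. Math. Soc.} \textbf{262} (1980), 521--531.

\bibitem{Kreiss} H.-O. Kreiss, ``\"Uber Matrizen die beschr\"ankte Halbgruppen erzeugen'', \textit{Math. Scand.} \textbf{7} (1959), 71--80.

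\bibitem{Littman} W.~Littman, ``The wave operator and $L_p$ norms'', \textit{J. Math. Mech.} \textbf{12} (1963), 55--68.

\bibitem{Miller} J.~Miller, ``On the resolvent of a linear operator associated with a well-posed Cauchy problem'', \textit{Math. Comp.} \textbf{22} (1968), 541--548.

\bibitem{RS} E.~Randles and L.~Saloff-Coste, ``Convolution powers of complex functions on $\Z^d$'', \textit{Rev. Mat. Iberoam.} \textbf{33} (2017), 1045--1121.

\bibitem{Stein} E.~M. Stein, \textsl{Harmonic Analysis}, Princeton University Press, 1993.

\bibitem{Thomee} V.~Thom\'ee, ``Stability theory for partial difference operators'', \textit{SIAM Rev.} \textbf{11} (1969), 152--195.

\bibitem{vanCasteren} J.~A. van Casteren, ``Operators similar to unitary or selfadjoint ones'', \textit{Pacific J. Math.} \textbf{104} (1983), 241--255.

\end{thebibliography}

\end{document}
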